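# The dimension threshold for root-$n$ inference in estimating equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta^*\in\mathbb R^p$ solve a population estimating equation. We determine, up to constants, how large $p$ can be if a coordinate of $\theta^*$ is to be estimated at rate $n^{-1/2}$, without sparsity or a correctly specified model. The threshold is $p\asymp n$ for analytic equations, $p\asymp n/(\log n)^{2\gamma}$ for equations of Gevrey order $1+\gamma$, and $p\asymp n^{1-1/s}$ for equations with $s$ derivatives. Below the threshold, one construction gives efficient, asymptotically normal estimators. For least squares and Poisson regression, $p=o(n)$ suffices. For logistic regression the threshold is $p\asymp n/\log n$, and no estimator can remove the logarithm.

## 1. Previous results and what is new

How many parameters can an estimating equation have before classical inference on one of them becomes impossible? The question goes back to Huber [10] and Portnoy [18]. The best previous results known to me are these.

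* **Ordinary Z-estimators.** Gauss and Nagler [8] prove asymptotic normality for general equations, typically when $p^2/n\to0$. Lin et al. [13] show that this restriction cannot in general be removed for the plug-in estimator.
* **Bias correction for general equations.** The jackknife reaches $p\approx n^{2/3}$ [13]. Bonhomme et al. [3] construct moment functions that are Neyman-orthogonal to any chosen order.
* **Linear equations.** Chang and Kuchibhotla [4] treat misspecified least squares when $p\log^2n=o(n)$. Under different design conditions, empirical higher-order influence functions handle bilinear forms when $p\lesssim n/\log^3n$ [14, 15].
* **Known functionals of a mean.** The minimax rate under $s$ derivatives is $n^{-1/2}+(p/n)^{s/2}$ [11, 12, 16]. For Gevrey order $1+\gamma$, the sufficient condition in [4] is an effective dimension $o(n/(\log n)^{2\gamma+2})$.

This paper proves matching upper and lower thresholds for general nonlinear equations. For analytic equations, it extends the range of efficient inference from $p\approx n^{2/3}$ to the optimal range $p=o(n)$. This improves on [4] even for least squares. It also establishes a barrier at $n/\log n$ for logistic regression.

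The main tool is Lemma 5, which bounds the variance of a U-statistic of any degree by an expectation over a *complex Gaussian* perturbation. The perturbed equation can then be analysed by the contraction principle.

## 2. Results

We observe i.i.d. $Z_1,\dots,Z_n\sim P$. The function $\phi:\mathcal Z\times\mathbb R^p\to\mathbb R^p$, a closed convex set $\Theta$, and a constant $L\ge2$ are known. Write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for operator norms, and $\|\cdot\|_q$ for $L^q$ norms.

Let $\Phi(\theta)=E\phi(Z;\theta)$. Suppose $\Phi(\theta^*)=0$ and that $\Theta$ contains the ball $\mathcal B$ of radius $1/L$ about $\theta^*$. For all $\theta\in\Theta$ and unit vectors $a$, assume
$$
(\theta-\theta^*)^\top\Phi(\theta)\le-|\theta-\theta^*|^2/L,\qquad \|a^\top\phi(Z;\theta)\|_4\le L. \tag{A}
$$
The first inequality is the population form of the curvature condition in [8]. The function $\phi$ need not be a gradient.

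Smoothness is measured by the bounds
$$
\big\|a^\top\nabla^m\phi(Z;\theta)[v_1,\dots,v_m]\big\|_2\le L^{m+1}(m!)^{1+\gamma} \tag{S}
$$
for $\theta\in\mathcal B$ and unit vectors $a,v_1,\dots,v_m$. The derivatives involved are assumed continuous in $\theta$. We consider two families of classes.

* $\mathcal C^s$, for an integer $s\ge2$: (A) holds, and (S) holds with $\gamma=0$ for $1\le m\le s$.
* $\mathcal G^\gamma$, for $\gamma\ge0$: (A) holds, and (S) holds for all $m\ge1$. The class $\mathcal G^0$ is the analytic class.

Positive constants $c,C$ depend only on $L$ and on $s$ or $\gamma$, and may change from line to line. Put
$$
J=E\nabla\phi(Z;\theta^*),\qquad \psi_a(z)=-a^\top J^{-1}\phi(z;\theta^*),\qquad \nu_a^2=E\psi_a(Z)^2 .
$$
Thus $\psi_a$ is the usual nonparametric efficient influence function, and $\nu_a^2$ is the sandwich variance.

**Theorem 1 (upper bound).** There is an estimator $\hat\theta$ such that, for $n\ge C$, $p\le cn$, every unit vector $a$ and every $x>0$,
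$$
P\left(\Big|a^\top(\hat\theta-\theta^*)-\frac1n\sum_{i=1}^n\psi_a(Z_i)\Big|>x\Big(\frac{\sqrt p+\log^2n}{n}+b_n\Big)\right)\le\frac C{x^2}+\frac C{\log^2n},
$$
where
$$
b_n=\begin{cases}(p/n)^{s/2}&\text{in }\mathcal C^s,\\ \exp\{-c(n/p)^{1/(2\gamma)}\}&\text{in }\mathcal G^\gamma,\ \gamma>0,\\ 0&\text{in }\mathcal G^0.\end{cases}
$$

**Corollary 2 (efficient inference).** Suppose $\nu_a$ is bounded away from zero. Assume $p=o(n^{1-1/s})$ in $\mathcal C^s$, or $p\le cn/(\log n)^{2\gamma}$ in $\mathcal G^\gamma$ with $\gamma>0$, or $p=o(n)$ in $\mathcal G^0$. Then there is an estimator $\hat\nu_a$ with $\hat\nu_a/\nu_a\to1$ in probability, and
$$
\sqrt n\,a^\top(\hat\theta-\theta^*)/\hat\nu_a\ \Rightarrow\ N(0,1).
$$

Define the *minimax error* over a set of laws as the infimum of those $t$ for which some estimator $T$ satisfies $\sup_PP(|T-a^\top\theta^*|>t)\le1/50$. For given $(\phi,\Theta,a)$, take this over all laws satisfying the conditions of a class. Let $\mathcal E_{n,p}$ be the supremum of the result over $(\phi,\Theta,a)$. Theorem 1 gives $\mathcal E_{n,p}\le C(n^{-1/2}+b_n)$ for $p\le cn$.

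**Theorem 3 (matching lower bounds).** Let $L$ be a sufficiently large constant and $n\ge C$. Then
$$
\mathcal E_{n,p}\ge cn^{-1/2}+c\begin{cases}(p/n)^{s/2}&\text{in }\mathcal C^s,\text{ for }p\le n,\\ \exp\{-C(n/p)^{1/(2\gamma)}\}&\text{in }\mathcal G^\gamma,\ \gamma>0,\text{ for }p\le n,\\ \min(1,\sqrt p/n)&\text{in }\mathcal G^0,\text{ for all }p.\end{cases}
$$
Moreover, in $\mathcal G^0$ the condition $p=o(n)$ is necessary for an expansion as in Theorem 1 to hold uniformly with remainder $o_P(n^{-1/2})$.

Theorem 3 concerns the worst equation in a class. The logarithmic barrier also occurs for a standard equation. Consider
$$
\phi((X,Y);\theta)=\{Y-f(\theta^\top X)\}X .
$$
The choices $f(t)=t$, $f(t)=e^t$ and $f(t)=\sigma(t)=1/(1+e^{-t})$ give least squares, Poisson regression and logistic regression. In the last case $Y\in\{0,1\}$.

Fix $\Lambda\ge4$. Allow every law for which a root $\theta^*$ exists and
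$$
|\theta^*|\le\Lambda,\quad \|Y\|_8\le\Lambda,\quad EXX^\top\succeq I/\Lambda,\quad \|v^\top X\|_q\le\Lambda\sqrt q\quad(|v|=1,\ q\ge1). \tag{R}
$$

**Theorem 4 (regression).**

(a) Under (R), least squares and Poisson regression belong to $\mathcal G^0$, and logistic regression belongs to $\mathcal G^{1/2}$, with $L$ depending only on $\Lambda$. Corollary 2 therefore applies for $p=o(n)$ in the first two cases and for $p\le cn/\log n$ in the third.

(b) For logistic regression and $C\le p\le n$, the minimax error for $\theta_1^*$ over (R) is at least
$$
c\sqrt{p/n}\;\exp\Big(-5\sqrt{n\log n/p}\Big).
$$

When $p\ge400\,n/\log n$, this lower bound is at least $cn^{-1/4}/\sqrt{\log n}$. When $p\log n/n\to\infty$, it is $n^{-o(1)}$, so no polynomial rate is possible. In particular, root-$n$ inference in the proportional regime, available for a correct model with Gaussian design [21], cannot extend to (R).

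## 3. A variance inequality

Let $X_1,\dots,X_N$ be i.i.d. in a finite-dimensional real vector space, with mean $\mu$ and finite second moments. Write a real polynomial as $H(x)=\sum_kH_k[x,\dots,x]$, with $H_k$ symmetric and $k$-linear. Its U-statistic is
$$
\widehat H=\sum_k\frac1{(N)_k}\sum_{i_1,\dots,i_k\text{ distinct}}H_k[X_{i_1},\dots,X_{i_k}],\qquad (N)_k=\frac{N!}{(N-k)!}.
$$
It is unbiased for $H(\mu)$. We extend $H$ to complex arguments as a polynomial.

**Lemma 5.** Let $G,G'$ be centred Gaussian vectors with the covariance of $X_1$, with $G,G',X_1$ independent. Put $\xi=(G+iG')/\sqrt N$. If $\deg H\le N/2$, then
$$
\operatorname{Var}\widehat H\le\frac1N\,E\big|H'(\mu+\xi)[X_1-\mu]\big|^2 .
$$

*Proof.* Expand $H(\mu+x)=\sum_jT_j[x,\dots,x]$ with $T_j$ symmetric. On the span of the support of $X_1-\mu$, choose coordinates in which its covariance is the identity. Let $t_j$ be the Hilbert–Schmidt norm of $T_j$ in these coordinates.

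Substituting $X_i=\mu+(X_i-\mu)$ shows that $\widehat H$ is the sum of the U-statistics with kernels $T_j[X_1-\mu,\dots,X_j-\mu]$. Terms with different index sets are orthogonal. Since $(N)_j\ge N(N/2)^{j-1}$,
$$
\operatorname{Var}\widehat H=\sum_{j\ge1}\frac{j!\,t_j^2}{(N)_j}\le\frac1N\sum_{j\ge1}j!\,(2/N)^{j-1}t_j^2 .
$$

In the same coordinates, $\xi=\sqrt{2/N}\,\zeta$ with $\zeta$ standard complex Gaussian. The monomials $\zeta^\alpha$ are orthogonal, with $E|\zeta^\alpha|^2=\alpha!$. Hence $E|S[\zeta,\dots,\zeta]|^2=k!\,\|S\|_{\rm HS}^2$ for a symmetric $k$-tensor $S$, and different degrees are orthogonal. Therefore
$$
E\big|H'(\mu+\xi)[X_1-\mu]\big|^2=\sum_{j\ge1}j^2(j-1)!\,(2/N)^{j-1}t_j^2 .
$$
Compare the two sums term by term. ∎

The ingredients are Hoeffding's decomposition [9] and Bargmann's isometry [2]. The link between U-statistics and Gaussian chaos is classical [5], as is the use of imaginary noise for unbiased estimation [20].

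The benefit here is that empirical derivative tensors can have very large operator norms, whereas Gaussian tensors with the same covariance have norms of order $\sqrt{p/n}$.

## 4. The estimator

Set
$$
\eta=L^{-5},\qquad Q=I+\eta J,\qquad q_0=(1-L^{-6})^{1/2}.
$$
Conditions (A) and (S) give $v^\top Jv\le-|v|^2/L$ and $\|J\|\le L^2$. Expanding $|Qv|^2$ gives $\|Q\|\le q_0$. Put
$$
\rho=q_0^{-1/3},\qquad\kappa=q_0^{1/3},\qquad K=\lceil\log n/\log\rho\rceil,\qquad N=2K .
$$
Then $1<\rho<2$, $\rho q_0<\kappa<1$ and $\rho^{-K}\le1/n$. Split the data into halves of sizes $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$.

**Pilot.** On the first half, start from any fixed $\theta_1\in\Theta$ and run projected stochastic approximation:
$$
\theta_{t+1}=\Pi_\Theta\Big(\theta_t+\frac L{t+1}\phi(Z_t;\theta_t)\Big),\qquad\tilde\theta=\theta_{n_1+1}.
$$

**Fixed-point problem.** For a degree $M$ chosen in Section 5, define
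$$
g_z(u)=u+\eta\sum_{m=0}^M\frac1{m!}\nabla^m\phi(z;\tilde\theta)[u,\dots,u],\qquad\bar g=E_Z\,g_Z .
$$
These are elements of the finite-dimensional space of polynomial maps of degree at most $M$. The vector $\Delta=\theta^*-\tilde\theta$ is an approximate fixed point of $\bar g$.

For any such map $g$, the equation $u=t\,g(u)$ has a unique formal power series solution
$$
u(t;g)=\sum_{k\ge1}u_k(g)\,t^k .
$$
Each $u_k$ is a homogeneous polynomial of degree $k$ in the coefficients of $g$. For example, $u_1=g(0)$ and $u_2=g'(0)g(0)$.

**Unbiased correction.** Divide the second half into $N$ equal blocks, discarding fewer than $N$ observations. Let $n'$ be the number retained. Let $g^{(j)}$ be the average of $g_{Z_i}$ over block $j$, and let $\hat u_k$ be the U-statistic of $u_k$ based on $g^{(1)},\dots,g^{(N)}$. Define
$$
\check\theta=\tilde\theta+\sum_{k=1}^K\hat u_k .
$$
Exchange the halves to obtain $\check\theta'$, and set $\hat\theta=(n_2\check\theta+n_1\check\theta')/n$.

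Unbiased estimation of a polynomial approximation around a pilot is the principle behind [3, 4, 11, 19].

**Computation.** Iterate $u\leftarrow\sum_jx_jg^{(j)}(u)$ a total of $K$ times, starting from zero, over the algebra $\mathbb R[x_1,\dots,x_N]/(x_1^2,\dots,x_N^2)$. The sum of the coefficients of degree $k$ is $(N)_k\hat u_k$. This is the subset recursion used in colour coding [1].

The algebra has dimension $2^N=n^{O(1)}$. In the regression examples, $g_z(u)-u$ is $X$ times a univariate polynomial in $X^\top u$. There $\hat\theta$ takes polynomially many arithmetic operations, with an exponent depending on $L$.

## 5. Proof of the upper bounds

**Lemma 6 (pilot).** We have $E|\tilde\theta-\theta^*|^2\le Cp/n$. There is a constant $C_0$ such that, for $d\ge p$,
$$
P\big(|\tilde\theta-\theta^*|>C_0\sqrt{d/n}\big)\le C/d+C/n .
$$

*Proof.* Write $e_t=|\theta_t-\theta^*|^2$, $\phi_t=\phi(Z_t;\theta_t)$ and $D_t=(\theta_t-\theta^*)^\top(\phi_t-\Phi(\theta_t))$. Projection is nonexpansive, so (A) gives
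$$
t(t+1)e_{t+1}\le(t-1)t\,e_t+2LtD_t+L^2|\phi_t|^2 .
$$
Summing,
$$
m(m+1)e_{m+1}\le2L\sum_{t\le m}tD_t+L^2\sum_{t\le m}|\phi_t|^2. \tag{1}
$$
Given the past, $D_t$ has mean zero and variance at most $L^2e_t$. Also, $|\phi_t|^2$ has conditional mean at most $L^2p$ and conditional second moment at most $L^4p^2$.

Taking expectations in (1) gives $Ee_t\le L^4p/t$ for $t\ge2$. This also holds for $t=1$, because (A) implies $|\theta_1-\theta^*|\le L^2$. Hence $\operatorname{Var}(\sum_{t\le m}tD_t)\le L^6pm^2$.

By Chebyshev's inequality, the first sum in (1) exceeds $md$ with probability at most $L^6/d$. Applied to the martingale part of the second sum, it shows that this sum exceeds $2L^2md$ with probability at most $1/m$. Take $m=n_1$. ∎

**Proposition 7.** Let $d\ge p+\log^2n$ and $r=\sqrt{d/n}$. Fix $\tilde\theta$ with $|\Delta|\le C_0r$. Suppose $1\le M\le K$ and that (S) holds up to order $M+1$. There are constants $c_0,C_1$ such that, if $(M+1)^\gamma r\le c_0$ and $n\ge C$, then
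$$
\Big\|a^\top(\check\theta-\theta^*)-\frac1{n_2}\sum_{i>n_1}\psi_a(Z_i)\Big\|_2\le C\frac{\sqrt d}n+C\{C_1(M+1)^\gamma r\}^{M+1}.
$$

*Proof.* We take $c_0$ small enough that $\tilde\theta\in\mathcal B$.

**Step 1: coefficient bounds.** Write a complex polynomial map as $h(u)=\sum_{m\le M}h_m[u,\dots,u]$ with $h_m$ symmetric. Put
$$
B=16L,\qquad w_m=B^{m+1}(m!)^\gamma,\qquad\|h\|_*=\max_{m\le M}\|h_m\|/w_m,
$$
where operator norms are taken over complex unit vectors.

Split complex unit vectors $v_0,\dots,v_m$ into real and imaginary parts. Conditions (A) and (S) give
$$
\big\|v_0^\top(g_Z)_m[v_1,\dots,v_m]\big\|_2\le2^{m+2}L^{m+1}(m!)^\gamma\le4^{-(m+1)}w_m. \tag{2}
$$
In particular, $\|\bar g\|_*\le1$.

Let $W(x)=\sum_{m\le M}w_mx^m$ and $R=(2BM^\gamma)^{-1}$. We have $m!\le M^{m-1}$ for $1\le m\le M$, and $m!\le2M^{m-2}$ for $2\le m\le M$. Geometric summation gives $W(R)+W'(R)+W''(R)\le C$. Consequently, for complex $|u|\le R$ and $|v|=1$,
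$$
|h(u)|+\|h'(u)\|+\|h''(u)\|\le C\|h\|_*, \tag{3}
$$
$$
\|v^\top g_Z(u)\|_2\le C,\qquad\|v^\top(g_Z(u)-g_Z(0))\|_2\le C|u|. \tag{4}
$$

**Step 2: the Gaussian perturbation.** Let $\xi=(G+iG')/\sqrt{n'}$, where $G,G'$ are independent centred Gaussian polynomial maps with the covariance of $g_Z$. We claim that
$$
P\big(\|\xi\|_*>C\sqrt{(p+x)/n}\big)\le e^{-x}\qquad(x\ge0). \tag{5}
$$

Take a $1/2$-net of the unit sphere of $\mathbb C^p$ with at most $25^p$ points. Restricting all $m+1$ arguments to the net loses at most a factor $2^{m+1}$ in $\|\xi_m\|$.

Each value $y=v_0^\top\xi_m[v_1,\dots,v_m]$ is circular complex Gaussian, so $P(|y|^2>tE|y|^2)\le e^{-t}$. By (2), $E|y|^2\le2\cdot16^{-(m+1)}w_m^2/n'$. Take $t=(m+1)(p\log25+1)+x$. A union bound over the net and over $m$ proves (5).

**Step 3: contraction.** Suppose that a complex map $g$ and numbers $t_0>0$ and $R'\le R$ satisfy
$$
t_0|g(0)|\le(1-\kappa)R',\qquad t_0\sup_{|u|\le R'}\|g'(u)\|\le\kappa. \tag{6}
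$$
For $|t|\le t_0$, the map $tg$ is then a $\kappa$-contraction of the ball of radius $R'$. Its fixed point is a uniform limit of polynomials in $t$. It is therefore continuous on the closed disc and holomorphic inside, with Taylor series $u(t;g)$.

Differentiating the formal identity $u=tg(u)$ with respect to $g$, in a direction $h$, gives
$$
\sum_{k\ge1}a^\top u_k'(g)[h]\,t^k=v(t)^\top h(u(t;g)),\qquad v(t)^\top=t\,a^\top\{I-tg'(u(t;g))\}^{-1}. \tag{7}
$$
The right side is also holomorphic, and $|v(t)|\le t_0/(1-\kappa)$. Cauchy's formula, Minkowski's inequality and (4) yield
$$
|u_k(g)|\le R't_0^{-k},\qquad\|a^\top u_k'(g)[g_Z]\|_2\le Ct_0^{1-k}. \tag{8}
$$
Here $g$ is fixed, and the $L^2$ norm is over $Z$.

**Step 4: variance.** Define
$$
F(g)=\sum_{k\le K}a^\top u_k(g),\qquad v_*^\top=a^\top(I-Q)^{-1},\qquad\ell(g)=v_*^\top g(0),\qquad H=F-\ell .
$$
Note that $\ell(g_z)=-a^\top J^{-1}\phi(z;\tilde\theta)$. Apply Lemma 5 to the block averages. Centring only reduces a second moment, so
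$$
\operatorname{Var}\widehat H\le\frac1{n'}\,E_\xi\big\|H'(\bar g+\xi)[g_Z]\big\|_2^2. \tag{9}
$$

Put $g=\bar g+\xi$. By (5), the event $\mathcal A=\{\|\xi\|_*\le Cr\}$ has probability at least $1-e^{-d}$. Condition (S) for $m=1,2$ gives $|\bar g(0)|\le Cr$ and $\|\bar g'(0)-Q\|\le Cr$. On $\mathcal A$, it follows from (3) that
$$
|g(0)|\le Cr,\qquad\|g'(u)-Q\|\le C(r+|u|)\quad(|u|\le R).
$$

Choose $C_2\ge C_0$ large, and then $c_0$ small. Because $\rho q_0<\kappa$, condition (6) holds on $\mathcal A$ with $t_0=\rho$ and $R'=C_2r$. Thus $|u(1;g)|\le Cr$, and the resolvent identity gives $|v(1)-v_*|\le Cr$.

Evaluate (7) at $t=1$, bound the terms $k>K$ by (8), and use (4). On $\mathcal A$ this gives
$$
\|H'(g)[g_Z]\|_2\le\big\|v(1)^\top g_Z(u(1;g))-v_*^\top g_Z(0)\big\|_2+C\rho^{-K}\le Cr .
$$

For arbitrary $\xi$, put $\Gamma=1+\|\xi\|_*$. By (3), condition (6) holds with $R'=R$ and $t_0=cR/\Gamma$. Hence (8) gives
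$$
\|H'(g)[g_Z]\|_2\le(C\Gamma/R)^K .
$$
By (5), $\|\Gamma\|_{4K}\le1+C\sqrt{(p+K)/n}\le C$. Also $R^{-1}\le C(\log n)^\gamma$. By Cauchy–Schwarz, the contribution of $\mathcal A^c$ to the expectation in (9) is at most
$$
(C/R)^{2K}e^{-d/2}\le\exp\{C\log n\log\log n-\tfrac12\log^2n\}\le1/n .
$$
We conclude that
$$
\operatorname{Var}\widehat H\le Cr^2/n. \tag{10}
$$

**Step 5: bias.** Since $\Phi(\theta^*)=0$, Taylor's formula with integral remainder gives
$$
|\bar g(\Delta)-\Delta|\le L^{M+2}((M+1)!)^\gamma|\Delta|^{M+1}.
$$
By Step 4 with $\xi=0$, the map $\bar g$ is a $\kappa$-contraction of a ball containing $\Delta$. Therefore $|u(1;\bar g)-\Delta|\le|\bar g(\Delta)-\Delta|/(1-\kappa)$. Together with (8), this yields
$$
|F(\bar g)-a^\top\Delta|\le C\{C_1(M+1)^\gamma r\}^{M+1}+C/n. \tag{11}
$$

**Step 6: conclusion.** We have
$$
a^\top(\check\theta-\theta^*)=\{\hat\ell-\ell(\bar g)\}+\{\widehat H-H(\bar g)\}+\{F(\bar g)-a^\top\Delta\}.
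$$
The last two terms are controlled by (10) and (11).

The first term is the centred average of $-a^\top J^{-1}\phi(Z_i;\tilde\theta)$ over the retained observations. By (S), replacing $\tilde\theta$ by $\theta^*$ changes it by at most $Cr/\sqrt n$ in $L^2$. Restoring the discarded observations changes it by at most $C\sqrt N/n$ in $L^2$. Both quantities are at most $C\sqrt d/n$. ∎

**Proof of Theorem 1.** Take $d=p+\log^2n$ and $c_1=\min\{c_0,1/(2C_1)\}$. Choose
$$
M+1=\begin{cases}s&\text{in }\mathcal C^s,\\ \min\{K,\lfloor(c_1/r)^{1/\gamma}\rfloor\}&\text{in }\mathcal G^\gamma,\ \gamma>0,\\ K&\text{in }\mathcal G^0.\end{cases}
$$
For $p\le cn$ and $n\ge C$, Proposition 7 applies.

Its last term is at most $Cr^s$ in the first case, and at most $C2^{-(M+1)}$ in the other two. Since $2^{-K}\le1/n$ and $d\le2\max(p,\log^2n)$, this term is always at most $C(b_n+\log^2n/n)$.

Apply Chebyshev's inequality conditionally on the pilot, and add the failure probability from Lemma 6. Do the same with the halves exchanged, and take the weighted average. ∎

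**Proof of Corollary 2.** The remainder in Theorem 1 is $o_P(n^{-1/2})$. Since $\|\psi_a\|_4\le L^2$, Lyapunov's theorem gives the limit with $\nu_a$ in place of $\hat\nu_a$.

To estimate $\nu_a$, divide the second half into two equal parts. On the first part, run the pilot algorithm with step sizes $2L/(t+1)$ for the estimating function
$$
b\mapsto\nabla\phi(Z;\tilde\theta)^\top b-a,\qquad |b|\le2L .
$$
On the event $|\Delta|\le C_0r$, for large $n$, this function satisfies the first inequality in (A) with constant $2L$. Its squared norm has mean at most $Cp$, and its population root is within $Cr$ of $J^{-\top}a$. The expectation bound in Lemma 6 uses only monotonicity and this second moment. Hence the output satisfies $|\tilde b-J^{-\top}a|=O_P(r)$.

Let $\hat\nu_a^2$ be the average of $\{\tilde b^\top\phi(Z_i;\tilde\theta)\}^2$ over the remaining part. Its conditional mean is $\nu_a^2+O_P(r)$, and its conditional variance is $O(1/n)$. ∎

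**Remark (weaker moments).** Proposition 7 uses only second moments. Suppose the $L^4$ bound in (A) is weakened to an $L^2$ bound. In $\mathcal G^0$ with $p=o(n)$, take $d=\sqrt{np}+\log^2n$ and apply Markov's inequality to the pilot. The remainder is still $o_P(n^{-1/2})$. For least squares, this expansion needs only fourth moments of $Y$ and of the marginals $v^\top X$.

## 6. Proof of Theorem 3

The term $n^{-1/2}$ follows from the usual two-point bound for a Gaussian mean, with $\phi=z-\theta$. It dominates when $p\le8$, so let $D=p-1\ge8$.

Write $\theta=(\beta,\mu)\in\mathbb R\times\mathbb R^D$. Let $\Theta$ be the ball of radius 3, and consider
$$
\phi(z;\theta)=(f(\mu)-\beta,\ z-\mu),\qquad Z\sim N(\mu^*,I_D),\quad|\mu^*|\le1 .
$$
Then $\beta^*=f(\mu^*)$. If $|f|\le1$ and $|\nabla f|\le1$ on $|\mu|\le3$, then $(\theta-\theta^*)^\top\Phi(\theta)\le-|\theta-\theta^*|^2/2$. So (A) holds for large $L$, and (S) reduces to bounds on the derivatives of $f$.

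**The analytic class.** Take $f(\mu)=|\mu|^2/9$. Compare $\mu^*=0$ with $\mu^*$ uniform on $\{\pm\tau\}^D$, where $\tau^2=\min\{1/(2n\sqrt D),1/D\}$. The chi-square divergence between the sample laws is
$$
\cosh(n\tau^2)^D-1\le e^{1/8}-1 .
$$
Their total variation distance is therefore below $1/4$. The targets differ by $D\tau^2/9\asymp\min(1,\sqrt p/n)$, which proves the bound.

Here $\psi_a(Z)=\nabla f(\mu^*)^\top(Z-\mu^*)$. Its sample average has standard deviation at most $\sqrt{D\tau^2/n}$, which is $o(D\tau^2)$ as $n,D\to\infty$. If $p/n$ stays away from zero, a remainder $o_P(n^{-1/2})$ is also $o_P(D\tau^2)$. Such an expansion would give a consistent test between the two hypotheses, which is impossible.

**Bump functions.** For $0<\varrho\le1$ and $\gamma>0$, let $t(x)=\varrho-x^\top x/\varrho$. Define
$$
\chi_\varrho(x)=\exp\{-t(x)^{-1/\gamma}\}\quad(|x|<\varrho),\qquad\chi_\varrho(x)=0\quad\text{otherwise}.
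$$
For $|x|<\varrho$ and complex $|z|\le c\,t(x)$, we have $|t(x+z)-t(x)|\le3c\,t(x)$. For small $c=c(\gamma)$, the local holomorphic extension is therefore bounded by $\exp\{-t(x)^{-1/\gamma}/2\}$. Cauchy's inequality on a polydisc with radii $c\,t(x)/m$ gives
$$
\|\nabla^m\chi_\varrho(x)\|\le\Big(\frac m{c\,t(x)}\Big)^me^{-t(x)^{-1/\gamma}/2}\le C^m(m!)^{1+\gamma}.
$$
The constant is independent of $\varrho$ and $D$. The middle expression tends to zero at the boundary, so $\chi_\varrho$ is smooth. Its height is $\chi_\varrho(0)=\exp(-\varrho^{-1/\gamma})$.

For $\mathcal C^s$, use instead the bump $\varrho^s\chi_1(x/\varrho)$, with $\gamma=1$ in $\chi_1$. Its height is $\varrho^s/e$, and its first $s$ derivatives are uniformly bounded.

**Decoding.** This argument is due to Nemirovski [16]; see also [12]. By the Varshamov–Gilbert bound, there is a set $\mathcal W\subset\{\pm1\}^D$ of size at least $e^{D/8}$ with Hamming distances at least $D/4$. Put
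$$
\mu_w=\frac w{8\sqrt n},\qquad\varrho=\frac1{16}\sqrt{D/n}.
$$
The open balls of radius $\varrho$ about the points $\mu_w$ are disjoint. With $\chi$ the appropriate bump and $c$ small, each function
$$
f_k(\mu)=c\sum_{w\in\mathcal W}w_k\,\chi(\mu-\mu_w),\qquad k=1,\dots,D,
$$
gives an equation in the required class. Moreover, $f_k(\mu_w)=c\chi(0)w_k$.

Suppose $\mathcal E_{n,p}<c\chi(0)$. Then each sign $w_k$ can be recovered with error probability at most $1/50$. By Markov's inequality, fewer than $D/8$ signs are wrong with probability at least $0.84$. On that event, the nearest codeword is $w$.

For uniform $w$, the mutual information between $w$ and the sample is at most $n|\mu_w|^2/2=D/128$. Fano's inequality bounds the probability of recovering $w$ by
$$
\frac{D/128+\log2}{D/8}<0.76 .
$$
This is a contradiction. Hence $\mathcal E_{n,p}\ge c\chi(0)$, which gives the remaining two bounds. ∎

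## 7. Proof of Theorem 4

### Part (a)

Take $\Theta=\{|\theta|\le\Lambda+1\}$. The moment bound in (A) follows from Hölder's inequality.

By Cauchy–Schwarz and (R), there is $T_0=T_0(\Lambda)$ such that
$$
E\big[(v^\top X)^2\mathbf 1\{|\theta^\top X|\le T_0\}\big]\ge1/(2\Lambda)
$$
for all $\theta\in\Theta$ and unit $v$. Since $f'$ is positive and continuous,
$$
-\nabla\Phi(\theta)=E[f'(\theta^\top X)XX^\top]\succeq c_*I\qquad(\theta\in\Theta). \tag{12}
$$
This uses only the conditions on $X$. Integrating along a segment gives the first inequality in (A).

For unit vectors $v_0,\dots,v_m$, Hölder's inequality gives
$$
\Big\|e^{|\theta^\top X|}\prod_{j=0}^mv_j^\top X\Big\|_2\le C\big(2\Lambda\sqrt{m+1}\big)^{m+1}\le C^{m+1}(m!)^{1/2}.
$$
For least squares and Poisson regression, $|f^{(m)}(t)|\le e^{|t|}$ when $m\ge1$. So (S) holds with $\gamma=0$.

The logistic function is bounded and holomorphic in a strip about the real line. Thus $|\sigma^{(m)}|\le C^mm!$, and (S) holds with $\gamma=1/2$. ∎

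### Part (b)

We perturb a correctly specified model by a rapid oscillation along its unknown regression direction. Oscillating perturbations are standard in deconvolution lower bounds [6, 7]. Here the role of measurement error is played by uncertainty about the direction.

**Construction.** Let $D=p-1$, and set
$$
\omega^2=2n\log n/D,\qquad\delta_1=c_2\sqrt{D/n},
$$
where $c_2\le1/2$ is a small constant.

For $\mu\in\mathbb R^D$ and $\delta\in\{0,\delta_1\}$, define $P_{\mu,\delta}$ as follows. Draw $V\sim N(\mu,I_D)$. Then draw $T\in\{\pm1\}$ with
$$
P(T=t\mid V)=\tfrac12\{1+\delta t\cos(2\omega\mu^\top V)\}.
$$
Let $Y$ be an independent fair Bernoulli variable, and put $U=(T,V)$ and $X=(2Y-1)U$. Observing $(X,Y)$ is equivalent to observing $(U,Y)$, and
$$
\phi((X,Y);\theta)=\sigma(-\theta^\top U)\,U .
$$

Suppose for now that $1/2\le|\mu|^2\le2$. For unit $v$,
$$
\|v^\top X\|_q\le1+\sqrt2+\sqrt q\le4\sqrt q .
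$$
When $\delta=0$, we have $EXX^\top\succeq I$. The density of $P_{\mu,\delta}$ relative to $P_{\mu,0}$ is at least $1/2$, so $EXX^\top\succeq I/2$ in general. Thus (12) holds with $\Lambda=4$.

**The targets are separated.** Let $\theta^0=(0,2\mu)$, $S=2\mu^\top V$ and $\tau=2|\mu|$.

The density of $V$ at $v$, multiplied by $\sigma(-2\mu^\top v)$, is proportional to $e^{-|v|^2/2}\operatorname{sech}(\mu^\top v)$. This function is even. Therefore $E[\sigma(-S)V]=0$, and
$$
\Phi(\theta^0)=\delta A\,e_1,\qquad A=E[\sigma(-S)\cos(\omega S)].
$$

We have $S\sim N(\tau^2/2,\tau^2)$, whose density is $e^{s/2-\tau^2/8}$ times that of $N(0,\tau^2)$. Also,
$$
\sigma(-s)e^{s/2}=\tfrac12\operatorname{sech}(s/2)=\tfrac12\int_{\mathbb R}e^{its}\operatorname{sech}(\pi t)\,dt .
$$
It follows that
$$
A=\tfrac12e^{-\tau^2/8}\int_{\mathbb R}\operatorname{sech}(\pi t)\,e^{-\tau^2(t-\omega)^2/2}\,dt\ge ce^{-\pi\omega},
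$$
where the last step restricts the integral to $[\omega-1,\omega]$.

Choose $c_2<c_*$. Since $|\Phi(\theta^0)|\le c_2$, (12) shows that the convex logistic risk has its minimiser $\theta^*$ within distance 1 of $\theta^0$. In particular $|\theta^*|\le4$, so (R) holds.

If $\delta=0$, then $\theta_1^*=0$. If $\delta=\delta_1$, let $\bar H$ be the average of $-\nabla\Phi$ along the segment from $\theta^0$ to $\theta^*$. Then $\bar H(\theta^*-\theta^0)=\delta_1Ae_1$. The matrix $\bar H$ is positive definite, with $\bar H_{11}\le1/4$. Hence
$$
\theta_1^*=\delta_1A\,(\bar H^{-1})_{11}\ge\delta_1A/\bar H_{11}\ge c\,\delta_1e^{-\pi\omega}. \tag{13}
$$

**The hypotheses are indistinguishable.** Draw $\mu\sim N(0,I_D/D)$, without restricting its norm. Let $\mathbb Q_0$ and $\mathbb Q_1$ be the resulting sample laws for $\delta=0$ and $\delta=\delta_1$.

The law of $\mathbf V=(V_1,\dots,V_n)$ is the same under both. Given $\mathbf V$, the vector $\mu$ is Gaussian with covariance $I_D/(n+D)$, and
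$$
\frac{d\mathbb Q_1}{d\mathbb Q_0}=E_{\mu\mid\mathbf V}\prod_{i=1}^n\{1+\delta_1T_i\cos(2\omega\mu^\top V_i)\}.
$$
Under $\mathbb Q_0$, the $T_i$ are independent fair signs, independent of $\mathbf V$. Expanding the product gives
$$
\chi^2(\mathbb Q_1,\mathbb Q_0)=\sum_{\varnothing\ne I\subset[n]}\delta_1^{2|I|}\,E\Big(E_{\mu\mid\mathbf V}\prod_{i\in I}\cos(2\omega\mu^\top V_i)\Big)^2. \tag{14}
$$

Fix $I$ with $|I|=k$. The product of cosines is the average of $\exp(2i\omega\mu^\top W_\varepsilon)$ over sign vectors $\varepsilon$, where $W_\varepsilon=\sum_{i\in I}\varepsilon_iV_i$. By Jensen's inequality and the Gaussian characteristic function, the expectation in (14) is at most
$$
E\exp\Big(-\frac{4\omega^2|W_\varepsilon|^2}{n+D}\Big).
$$

Given $\mu$ and $\varepsilon$, the vector $W_\varepsilon$ is Gaussian with covariance $kI_D$. Whatever its mean, $Ee^{-\lambda|W_\varepsilon|^2}\le(1+2\lambda k)^{-D/2}$ for $\lambda\ge0$. Since $D\le n$, the last display is at most
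$$
\Big(1+\frac{8k\log n}D\Big)^{-D/2}\le n^{-2k}+2^{-D/2}.
$$
The final inequality uses $\log(1+y)\ge y/2$ when $y\le1$, and $1+y\ge2$ otherwise. Summing in (14), and using $n\delta_1^2\le D/4$, we obtain
$$
\chi^2(\mathbb Q_1,\mathbb Q_0)\le(1+n^{-2})^n-1+2^{-D/2}e^{D/4}\longrightarrow0\qquad(D\to\infty).
$$

**Conclusion.** The prior probability of $1/2\le|\mu|^2\le2$ tends to one. Conditioning on this event gives two mixtures of laws satisfying (R) whose total variation distance tends to zero. The target is zero under the first and obeys (13) under the second.

By the usual reduction to testing [17], every estimator errs by at least half the gap in (13), with probability at least $1/2-o(1)$, under some law in (R). Finally, $\pi\omega\le5\sqrt{n\log n/p}$ for $p\ge5$. ∎

## 8. Scope

The upper bounds assume i.i.d. data, strong monotonicity and a differentiable estimating function. The thresholds are sharp in order, and their constants have not been optimised.

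The logistic lower bound uses misspecified alternatives, so it makes no claim about correctly specified models. For logistic regression, the threshold is determined, but the exact minimax rate above it remains open.

## References

1. N. Alon, R. Yuster and U. Zwick. Color-coding. *J. ACM*, 1995.
2. V. Bargmann. On a Hilbert space of analytic functions and an associated integral transform. *Comm. Pure Appl. Math.*, 1961.
3. S. Bonhomme, K. Jochmans, W. Newey and M. Weidner. Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.
4. W. Chang and A. K. Kuchibhotla. Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
5. E. Dynkin and A. Mandelbaum. Symmetric statistics, Poisson point processes, and multiple Wiener integrals. *Ann. Statist.*, 1983.
6. R. Carroll and P. Hall. Optimal rates of convergence for deconvolving a density. *J. Amer. Statist. Assoc.*, 1988.
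7. J. Fan. On the optimal rates of convergence for nonparametric deconvolution problems. *Ann. Statist.*, 1991.
8. J. Gauss and T. Nagler. Asymptotics for estimating a diverging number of parameters — with and without sparsity. arXiv preprint, 2024.
9. W. Hoeffding. A class of statistics with asymptotically normal distribution. *Ann. Math. Statist.*, 1948.
10. P. Huber. Robust regression: asymptotics, conjectures and Monte Carlo. *Ann. Statist.*, 1973.
11. V. Koltchinskii and M. Li. Functional estimation in high-dimensional and infinite-dimensional models. arXiv preprint, 2023.
12. V. Koltchinskii and M. Zhilova. Efficient estimation of smooth functionals in Gaussian shift models. *Ann. Inst. H. Poincaré Probab. Statist.*, 2021.
13. L. Lin, F. Su, W. Mou, P. Ding and M. Wainwright. When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909.
14. L. Liu, R. Mukherjee, W. Newey and J. Robins. Semiparametric efficient empirical higher order influence function estimators. arXiv preprint, 2017.
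15. N. Liu, C. Li, Y. Gu and L. Liu. Stabilized higher-order influence functions: statistical theory of a class of bilinear forms. arXiv:2607.04743.
16. A. Nemirovski. *Topics in Non-parametric Statistics*. Saint-Flour lecture notes, 2000.
17. A. Tsybakov. *Introduction to Nonparametric Estimation*. Springer, 2009.
18. S. Portnoy. Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. *Ann. Statist.*, 1988.
19. J. Robins, L. Li, E. Tchetgen and A. van der Vaart. Higher order influence functions and minimax estimation of nonlinear functionals. arXiv:0805.3040.
20. L. Stefanski. Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. *Comm. Statist. Theory Methods*, 1989.
21. P. Sur and E. Candès. A modern maximum-likelihood theory for high-dimensional logistic regression. *PNAS*, 2019.
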